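\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}

\title[Rational Divisors and Cubic Fourfolds]{On Rational Divisors and the Cremona Equivalence of Cubic Fourfolds}
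\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth cubic fourfold is rational if and only if a Cremona transformation maps it birationally onto a hyperplane, and that every birational map between smooth hypersurfaces in $\P^5$ is induced by a Cremona transformation. In any dimension, we show that a smooth variety $Y$ is rational once it contains a smooth rational divisor $V$ such that $\Pic(Y)\to\Pic(V)$ is surjective and some member of $|K_Y+2V|$ does not contain $V$.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$. Varieties are projective, except for those introduced as open subsets.

G.~Fano studied threefolds by means of their hyperplane sections, first when these are rational \cite{Fano15} and later when they are Enriques surfaces \cite{Fano38}. For the second class, A.~Sarikyan \cite{Sarikyan} obtained non-rationality results by constructing and comparing Mori fibre spaces. In the first class, the cubic threefold shows that rationality need not pass from a divisor to the ambient variety, see also \cite{CF}. We use Mori fibre spaces to show that, under an adjunction condition satisfied by the cubic threefold, this can only happen when some line bundle on the divisor does not extend.

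\begin{definition}
A {\itshape pair} $(Y,V)$ consists of a normal variety and a prime divisor on it. Given two pairs, a birational map $\phi\colon V\dashrightarrow V'$ {\itshape extends} if it is the restriction of a birational map $Y\dashrightarrow Y'$ that is an isomorphism at the generic point of $V$. When this holds with $Y=Y'=\P^{n+1}$, the hypersurfaces $V$ and $V'$ are {\itshape Cremona equivalent}. The pair $(Y,V)$ is {\itshape split} if the identification $V=V\times\{\infty\}$ extends to a birational map $Y\dashrightarrow V\times\P^1$.
\end{definition}

\begin{remark}\label{remark:split}
Every birational map between the divisors of two split pairs extends. Hyperplanes and smooth quadrics form split pairs with $\P^{n+1}$, as one sees by projecting from a suitable point.
\end{remark}

In a projective space, the extension problem has a positive answer in codimension at least two.

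\begin{theorem}[\cite{MP1}]
Any two birational embeddings of a variety of dimension $n$ in $\P^N$, where $N\geq n+2$, differ by a Cremona transformation.
\end{theorem}

This fails for hypersurfaces. A rational plane sextic with ten nodes is not Cremona equivalent to a line, and we refer to \cite{MP2} for the general theory. Smoothness does not remove the difficulty, as the following answer to a problem going back to M.~Gizatullin shows.

\begin{theorem}[\cite{Oguiso}]\label{theorem:oguiso}
There are isomorphic smooth quartic surfaces in $\P^3$ that are not Cremona equivalent.
\end{theorem}

The problem is of particular interest for cubic fourfolds. A very general one is not rational \cite{KKPY}, and according to the preprint \cite{OpenAI} the existence of an associated K3 surface does not imply rationality. On the other hand, F.~Russo and G.~Staglian\`o \cite{RS1,RS2} proved the rationality of the cubics of discriminants $26$, $38$ and $42$ by a construction in the ambient space. They found a surface $\Sigma$ in the cubic $V$ such that through a general point of $\P^5$ there passes a unique curve of a family of rational curves of degree $e$ that are $(3e-1)$-secant to $\Sigma$. The remaining intersection point identifies $V$ birationally with the base of this {\itshape congruence}. Cremona transformations were also used in \cite{FL} to produce birational maps between distinct cubics. It is natural to ask whether every birational map of a cubic fourfold to $\P^4$, or to another cubic, comes from $\P^5$. We prove that it does.

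\begin{maintheorem}\label{main1}
Let $V$ be a smooth prime divisor on a smooth variety $Y$ of dimension $n+1\geq3$. Assume that $\Pic(Y)\to\Pic(V)$ is surjective and that some member of $|K_Y+2V|$ does not contain $V$.
\begin{itemize}
\item[\textup{1)}] If $V$ is birationally ruled, then $(Y,V)$ is split.
\item[\textup{2)}] If $V$ is rational, then $Y$ is rational. Moreover, every birational map from $V$ to a hyperplane in $\P^{n+1}$ extends to a birational map $Y\dashrightarrow\P^{n+1}$.
\end{itemize}
\end{maintheorem}

The second result shows that Theorem \ref{theorem:oguiso} has no analogue in $\P^4$ or $\P^5$.

\begin{maintheorem}\label{main2}
Let $V,V'\subset\P^{n+1}$ be smooth hypersurfaces. Assume that one of the following holds:
\begin{itemize}
\item $n=3$ or $n=4$;
\item $n\geq3$ and $\deg V=\deg V'\geq n/2+1$.
\end{itemize}
Then every birational map $V\dashrightarrow V'$ extends to a Cremona transformation.
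\end{maintheorem}

The two theorems and their proofs give the following.

\begin{corollary}\label{corollary:cubic}
Let $V\subset\P^5$ be a smooth cubic fourfold.
\begin{itemize}
\item[\textup{1)}] $V$ is rational if and only if it is Cremona equivalent to a hyperplane.
\item[\textup{2)}] A smooth cubic fourfold is birational to $V$ if and only if it is Cremona equivalent to $V$.
\item[\textup{3)}] If $V$ is birationally ruled, then $V\times\P^1$ is rational.
\item[\textup{4)}] $V$ is rational if and only if there are a closed subset $\Sigma\subset V$ of dimension at most $2$ and a dominant map $\P^5\dashrightarrow\P^4$ whose general fibre is a rational curve meeting $V\setminus\Sigma$ transversally in exactly one point.
\end{itemize}
\end{corollary}

If the curves in 4) have degree $e$, then $3e-1$ of their intersections with $V$, counted with multiplicity, lie on $\Sigma$. In this sense every rational cubic fourfold carries a congruence. We do not claim that $\Sigma$ is an irreducible surface, we obtain no bound on $e$, and we do not determine which cubics are rational.

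For Fano's problem, Main Theorem \ref{main1} has the following consequence.

\begin{corollary}\label{corollary:fourfold}
A smooth fourfold that contains a smooth rational ample divisor is rational.
\end{corollary}

No credit is claimed for the principle that Mori fibre structures pass from a sufficiently positive divisor to the ambient variety. For ample divisors it goes back to A.~Sommese \cite{Sommese} and J.~Wi\'sniewski \cite{Wisniewski}, see also \cite{BdFL,BI,dFL}. Running a minimal model program in the ambient space of a cubic fourfold is the method of \cite{RS2}. We need a form of the principle that survives arbitrary blow-ups, after which the divisor is no longer ample, and we prove it in full in Section \ref{section:mmp}. There we keep $cK_Y+(c+1)V$ trivial near $V$, much as $K_Y+V$ is kept trivial in \cite{CK}. Our main results rest on the borderline case $c=1$. In this case a Mori fibre structure may fail to extend, and its failure forces the pair to split.

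\section{The Minimal Model Program Along a Divisor}\label{section:mmp}

Fix an integer $c\geq1$. In this section all pairs have dimension at least $3$, and numerical classes have real coefficients. We use the terminology of \cite{KM}. In particular, the total space of a Mori fibre space is $\Q$-factorial and terminal. By \cite[Corollaries 1.4.1 and 1.4.2]{BCHM}, klt flips exist, and the minimal model program with scaling terminates for $\Q$-factorial klt pairs with big boundary.

\subsection{Balanced Pairs}

\begin{definition}
A pair $(Y,X)$ is {\itshape balanced} if the following conditions hold:
\begin{itemize}
\item[(a)] $Y$ and $X$ are $\Q$-factorial and terminal, $(Y,X)$ is plt, and $Y$ is smooth at the generic point of every prime divisor of $X$;
\item[(b)] the restriction map $\Cl(Y)\to\Cl(X)$, which is defined thanks to (a), is surjective;
\item[(c)] $cK_Y+(c+1)X\sim\Gamma$ for an effective divisor $\Gamma$ disjoint from $X$.
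\end{itemize}
We call the pair {\itshape smooth} if both $Y$ and $X$ are smooth.
\end{definition}

For a balanced pair, the map $N_1(X)\to N_1(Y)$ is injective, and
\begin{equation}\label{eq:basic}
(K_Y+X)|_X=K_X,\qquad X|_X\equiv-cK_X,\qquad c(K_Y+X)\sim\Gamma-X.
\end{equation}
A {\itshape modification} of $(Y,X)$ is a birational morphism $Y^*\to Y$, with $Y^*$ normal, that is an isomorphism over a neighbourhood of $X$. A smooth modification of a smooth balanced pair is again balanced.

\begin{lemma}\label{lemma:prepare}
Let $(Y,V)$ be a smooth pair such that $\Pic(Y)\to\Pic(V)$ is surjective, and let $\Gamma\in|cK_Y+(c+1)V|$ be a divisor not containing $V$. Let $V\dashrightarrow X'$ be a birational map. Then there is a birational morphism $\widetilde Y\to Y$ such that, for the strict transform $W$ of $V$, the pair $(\widetilde Y,W)$ is smooth and balanced and $W\to X'$ is a morphism.

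If $\Gamma=0$, then $\widetilde Y\to Y$ can be taken to be an isomorphism outside a closed subset $\Sigma\subset V$ of codimension at least $2$ in $V$.
\end{lemma}
\begin{proof}
Let $\mu\colon Y_1\to Y$ be the blow-up of a smooth subvariety $Z\subset V$ of codimension $r$ in $V$. Denote by $E$ the exceptional divisor and by $V_1$ the strict transform of $V$. Then $V_1$ is the blow-up of $V$ along $Z$, the map $\Pic(Y_1)\to\Pic(V_1)$ is surjective, and
\[
cK_{Y_1}+(c+1)V_1\sim\Gamma_1=\mu^*\Gamma+(cr-c-1)E.
\]
If $r\geq2$, then $\Gamma_1$ is effective. After a sequence of such blow-ups we may assume that $V\to X'$ is a morphism and that all components of $\Gamma|_V$ are smooth.

Now let $Z$ be one of these components. Then $r=1$, and $\Gamma_1=\mu^*\Gamma-E$ is effective because $Z\subset\Supp\Gamma$. Moreover, $V_1\cong V$ and $\Gamma_1|_{V_1}=\Gamma|_V-Z$. After finitely many repetitions the restriction of $\Gamma$ is zero, which gives (c). If $\Gamma=0$ at the start, then all the centres lie over those of the first sequence of blow-ups.
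\end{proof}

\begin{definition}
A smooth balanced pair $(Y,W)$ is {\itshape fibred} if some smooth modification of it contains a dense open subset $U$ that is a $\P^1$-bundle with section $W\cap U$.
\end{definition}

\begin{remark}\label{remark:fibred}
A fibred pair is split. It can only exist for $c=1$, since a general fibre $C$ satisfies $0\leq\Gamma\cdot C=-2c+(c+1)$.
\end{remark}

\subsection{One Step of the Program}

Let $(Y,X)$ be a balanced pair, and let $\varphi\colon Y\to\overline Y$ be the contraction of a $(K_Y+X)$-negative extremal ray $R$. Put $\overline X=\varphi(X)$. If $\varphi$ is small, let $\varphi^+\colon Y^+\to\overline Y$ be its flip. If $\varphi$ is divisorial, put $Y^+=\overline Y$. In both cases $X^+$ denotes the strict transform of $X$.

\begin{lemma}\label{lemma:step}
One of the following holds:
\begin{itemize}
\item[\textup{(1)}] $\varphi$ is birational, and $Y\dashrightarrow Y^+$ is an isomorphism near $X$;
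\item[\textup{(2)}] $\varphi$ is birational, $X\cdot R>0$, the morphism $X\to\overline X$ is the contraction of a $K_X$-negative extremal ray, and $X\dashrightarrow X^+$ is the corresponding flip or divisorial contraction;
\item[\textup{(3)}] both $Y\to\overline Y$ and $X\to\overline Y$ are Mori fibre spaces;
\item[\textup{(4)}] a general fibre of $\varphi$ is $\P^1$, and $X\to\overline Y$ is birational.
\end{itemize}
In cases \textup{(1)} and \textup{(2)}, the pair $(Y^+,X^+)$ is balanced, and restriction of divisor classes commutes with push-forward.
\end{lemma}
\begin{proof}
Suppose that $\Gamma\cdot R<0$. Then $\Exc\varphi\subset\Supp\Gamma$ is disjoint from $X$, and $K_Y\cdot R<0$. This is case (1), and the last assertion is clear.

Suppose that $\Gamma\cdot R\geq0$. Then $X\cdot R>0$ by \eqref{eq:basic}, so $K_Y\cdot R<0$ and every positive-dimensional fibre of $\varphi$ meets $X$. The Kawamata--Viehweg vanishing theorem gives $R^1\varphi_*\O_Y(-X)=0$. Hence $\varphi_*\O_X=\O_{\overline X}$, so $\overline X$ is normal and $X\to\overline X$ has connected fibres. Since $N_1(X)\to N_1(Y)$ is injective, this morphism is either an isomorphism or the contraction of a $K_X$-negative extremal ray. If $\varphi$ is of fibre type, then $\overline X=\overline Y$, and we obtain (3) or (4).

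Let $\varphi$ be birational. Then $Y^+$ is $\Q$-factorial and terminal, and $(Y^+,X^+)$ is plt. In particular $X^+$ is normal, and $(K_{Y^+}+X^+)|_{X^+}=K_{X^+}+\Theta$, where $\Theta\geq0$ is the different. Take a common resolution $p\colon\widehat Y\to Y$, $q\colon\widehat Y\to Y^+$ on which the strict transform $\widehat X$ is smooth, and write
\[
p^*(K_Y+X)=q^*(K_{Y^+}+X^+)+G.
\]
The divisor $G$ is exceptional over $\overline Y$, and $-G$ is nef over $\overline Y$. Moreover, $G$ is negative on some curve in each fibre over $\varphi(\Exc\varphi)$. By the negativity lemma \cite[Lemma 3.39]{KM}, $G$ is effective and its support contains all these fibres. Since $\varphi(\Exc\varphi)\subset\overline X$, the effective divisor $G|_{\widehat X}$ is non-zero. On $\widehat X$ we have
\[
p^*K_X=q^*(K_{X^+}+\Theta)+G|_{\widehat X}.
\]

Let $P$ be a prime divisor of $X^+$. Its discrepancy with respect to $X$ is
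\[
-\mult_P\Theta-\mult_P(G|_{\widehat X}).
\]
As $X$ is terminal, both multiplicities vanish and $P$ is not exceptional over $X$. Therefore $\Theta=0$, the divisor $G|_{\widehat X}$ is exceptional over $X^+$, and $Y^+\dashrightarrow Y$ is an isomorphism at the generic point of every such $P$. Thus $Y^+$ is smooth at these points and restriction commutes with push-forward. Condition (b) for $(Y^+,X^+)$ follows.

Since $K_{X^+}$ is ample over $\overline X$, the variety $X^+$ is the relative canonical model of $X$ over $\overline X$. If $X\to\overline X$ were an isomorphism, we would get $X^+=X$ and $G|_{\widehat X}=0$, which is false. This gives (2), and shows that $X^+$ is $\Q$-factorial and terminal.

Finally, $R$ contains a curve of $X$, so $\Gamma\cdot R=0$. A positive-dimensional fibre of $\varphi$ meeting $\Supp\Gamma$ would therefore lie in $\Supp\Gamma$, although it meets $X$. Hence $\Gamma$ is disjoint from $X\cup\Exc\varphi$, and (c) holds on $Y^+$.
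\end{proof}

\subsection{Extending Ample Classes}

We call a class in $N^1(X)$ {\itshape nef-extendable} if it is the restriction of a nef class on some modification of $(Y,X)$. We define {\itshape ample-extendable} classes in the same way. For a smooth pair, the modification can be taken smooth: resolve it away from $X$ and, in the ample case, subtract a small exceptional divisor.

\begin{lemma}\label{lemma:add}
Let $(Y,X)$ be balanced, let $D\in N^1(X)$ be nef-extendable, and let $\epsilon\geq0$.
\begin{itemize}
\item[\textup{i)}] If $D-\epsilon K_X$ is nef, then it is nef-extendable.
\item[\textup{ii)}] If the pair is smooth, $\epsilon>0$ and $D-\epsilon K_X$ is ample, then this class is ample-extendable.
\end{itemize}
\end{lemma}
\begin{proof}
Let $L_0$ be a nef extension of $D$ to a modification $Y^*$, and put $L=L_0+\frac{\epsilon}{c}X$. By \eqref{eq:basic} we have $L|_X\equiv D-\epsilon K_X$. Thus $L$ is non-negative both on the curves contained in $X$ and on all other curves. This proves i).

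For ii), take $Y^*$ smooth. Let $Z\subset Y^*$ be a subvariety of dimension $m\geq1$ that meets $X$. If $Z\subset X$, then $L^m\cdot Z>0$. Otherwise
\[
L^m\cdot Z\geq\tfrac{\epsilon}{c}\,L^{m-1}\cdot X\cdot Z>0.
\]
The augmented base locus of a nef $\R$-divisor $L$ is the union of the positive-dimensional subvarieties $Z$ with $L^{\dim Z}\cdot Z=0$. This is Nakamaye's theorem, in the form proved in \cite{Birkar}. So this locus is disjoint from $X$.

Consequently $L\equiv A+\frac1aB$, where $A$ is ample, $a$ is a positive integer, and $B$ is a Cartier divisor whose base locus is disjoint from $X$. Let $\nu$ be the normalised blow-up of the base ideal of $|B|$. Then $\nu^*B\sim M+E$, where $M$ is free, $-E$ is $\nu$-ample and $E$ is disjoint from $X$. For small $\delta>0$, the class $\nu^*A-\delta E+\frac1aM$ is ample and restricts to $L|_X$.
\end{proof}

\begin{lemma}\label{lemma:back}
A step of type \textup{(1)} does not change the set of nef-extendable classes. For a step of type \textup{(2)}, let $D$ and $D^+$ be the pull-backs to $X$ and $X^+$ of a class in $N^1(\overline X)$. If $D^+$ is nef-extendable, then so is $D$.
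\end{lemma}
\begin{proof}
The first assertion follows by passing to the normalised graph of the birational map.

Consider a step of type (2). We know that $\varphi(\Exc\varphi)\subset\overline X$. The flipped curves are negative on $X^+$, so they lie in $X^+$. Therefore
\begin{equation}\label{eq:complement}
Y\setminus\varphi^{-1}(\overline X)\cong\overline Y\setminus\overline X\cong Y^+\setminus X^+.
\end{equation}
Let $L^+$ be a nef extension of $D^+$ to a modification $\mu$ of $(Y^+,X^+)$. As $Y^+$ is $\Q$-factorial, $\mu$ is the blow-up of a closed subscheme disjoint from $X^+$, and $L^+\equiv\mu^*B+E$ with $E$ exceptional. By \eqref{eq:complement}, we can blow up the same subscheme in $\overline Y$ and in $Y$.

Since $B|_{X^+}\equiv D^+$, the class $B$ is trivial on the flipped curves, and so it is pulled back from $\overline Y$. Hence $L^+$ is the pull-back of a class on the blow-up of $\overline Y$, which must be nef. The pull-back of that class to the blow-up of $Y$ is a nef extension of $D$.
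\end{proof}

For the rest of this section, $(Y,W)$ is a smooth balanced pair that is {\itshape not fibred}, and $W$ is {\itshape uniruled}. Let $H$ be an ample class on $W$. We keep the letter $H$ for its push-forwards. By an {\itshape $H$-program} we mean a minimal model program
\begin{equation}\label{eq:program}
W=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_k\longrightarrow T
\end{equation}
ending with a Mori fibre space, with extremal rays $R_0,\dots,R_k$, for which there are numbers $s_0\geq\dots\geq s_k>0$ such that
\begin{equation}\label{eq:scaling}
K_{X_i}+s_iH\ \text{ is nef},\qquad (K_{X_i}+s_iH)\cdot R_i=0.
\end{equation}
We say that \eqref{eq:program} {\itshape lifts} if it is induced by a sequence of steps of types (1) and (2) that starts from a smooth modification of $Y$ and is followed by a step of type (3).

\begin{lemma}\label{lemma:lift}
If $H$ is ample-extendable, then some $H$-program lifts.
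\end{lemma}
\begin{proof}
Let $L$ be an ample extension of $H$ to a smooth modification $Y^*$. Run the $(K_{Y^*}+W)$-program with scaling of $L$. By Lemma \ref{lemma:step}, its steps of types (2) and (3) restrict to steps satisfying \eqref{eq:scaling}.

If $t$ is any of the scaling numbers, then $K_W+tH$ is pseudo-effective, because it becomes nef after steps that are non-positive for it. But $K_W$ is not pseudo-effective. So all the scaling numbers exceed some $\delta>0$, and our program is also a program with scaling for $K_{Y^*}+W+\delta L$. Since $W+\delta L$ is $\R$-linearly equivalent to a big klt boundary, it terminates. Its last step is of fibre type, again because the scaling numbers exceed $\delta$.

Suppose that the last step is of type (4). Outside a subset of codimension at least $2$, the last variety is isomorphic to an open subset of $Y^*$. A general fibre avoids this subset, so $(Y,W)$ is fibred. This contradicts our assumption.
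\end{proof}

\begin{proposition}\label{prop:ample}
Every ample class on $W$ is ample-extendable.
\end{proposition}
\begin{proof}
The ample-extendable classes form a non-empty subset of the ample cone of $W$, which is open by (b). It is enough to show that it is also closed in this cone. So let $H$ be ample, and suppose that $H=\lim H_m$ with $H_m$ ample-extendable. For each $m$, choose an $H_m$-program that lifts, with scaling numbers $s_i^{(m)}$. These numbers lie between the pseudo-effective and nef thresholds of $K_W$ with respect to $H_m$. Hence they lie in a fixed compact subinterval of $(0,\infty)$.

We claim that, along a subsequence, the programs do not depend on $m$. Suppose that they agree up to $X_i$. Pass to a subsequence on which $s_j^{(m)}\to s_j$ for $j\leq i$. By continuity, $W\dashrightarrow X_i$ consists of steps of a program with scaling of $H$, and these steps are negative for $K_W+\frac12s_iH$. Thus on $X_i$ the class $\frac12s_iH$ is represented by a big klt boundary, and we can write
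\[
\tfrac12s_iH\equiv A+B,
\]
where $A$ is ample and $(X_i,B)$ is klt. The next ray of the $m$-th program is negative for $K_{X_i}+\frac12s_i^{(m)}H_m$. For large $m$ the class $\frac12s_i^{(m)}H_m-B-\frac12A$ is ample, so this ray is also negative for $K_{X_i}+B+\frac12A$. By the cone theorem there are finitely many such rays, and we may assume that it is independent of $m$. This procedure stops, since a program with scaling of $H$ terminates. The claim follows.

Passing to the limit in \eqref{eq:scaling}, we obtain an $H$-program \eqref{eq:program} that lifts. Fix one lift. We show by descending induction that $K_{X_i}+s_iH$ is nef-extendable. For $i=k$, this class is the pull-back of a nef class on $T$, and $X_k\to T$ extends to the ambient variety. Assume the assertion for some $i>0$. The class $K_{X_i}+s_{i-1}H$ is nef, and
\[
\frac{s_i}{s_{i-1}}\,(K_{X_i}+s_{i-1}H)=(K_{X_i}+s_iH)-\Bigl(1-\frac{s_i}{s_{i-1}}\Bigr)K_{X_i}.
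\]
So it is nef-extendable by Lemma \ref{lemma:add}. By Lemma \ref{lemma:back}, so is $K_{X_{i-1}}+s_{i-1}H$.

Finally, $s_0H=(K_W+s_0H)-K_W$ is ample-extendable by Lemma \ref{lemma:add}.
\end{proof}

\subsection{Extending Mori Fibre Spaces}

\begin{theorem}\label{theorem:extend}
Let $(Y,W)$ be a smooth balanced pair that is not fibred. Let $\pi\colon X'\to S$ be a Mori fibre space and $g\colon W\to X'$ a birational morphism. Then there is a balanced pair $(Y',X')$ such that $g$ extends to a birational map $Y\dashrightarrow Y'$ and $\pi$ extends to a Mori fibre space $Y'\to S$.
\end{theorem}
\begin{proof}
Choose an ample class $A$ on $S$ such that $H'=-K_{X'}+\pi^*A$ is ample, with $A=0$ if $S$ is a point. Choose a $g$-exceptional divisor $E$ such that $-E$ is $g$-ample. For small $\epsilon>0$, the class $H=g^*H'-\epsilon E$ is ample. Since $X'$ is terminal, we may also assume that for $1\leq s\leq2$
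\[
K_W+sH\equiv g^*\bigl(\pi^*A+(s-1)H'\bigr)+E_s,
\]
where $E_s$ is effective and its components are exactly the $g$-exceptional divisors.

By Proposition \ref{prop:ample} and Lemma \ref{lemma:lift}, there is an $H$-program \eqref{eq:program} that lifts. As $K_W+s_kH$ is not big, we have $s_k\leq1$. Let $j$ be the least index with $s_j\leq1$, and take $s>1$ close to $1$. Then $K_{X_j}+sH$ is nef, and $W\dashrightarrow X_j$ is negative for $K_W+sH$.

On a common resolution we now have two decompositions of the pull-back of $K_W+sH$. Each is the sum of a nef class pulled back from one of $X_j$, $X'$ and an effective divisor exceptional over that variety. By the negativity lemma they coincide. Since $\pi^*A+(s-1)H'$ is ample, the map $X_j\dashrightarrow X'$ is a morphism. It is small, because all components of $E_s$ are contracted on $X_j$. Hence it is an isomorphism, as $X'$ is $\Q$-factorial.

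The class $K_{X'}+s_jH'$ is nef, so $s_j=1$. Thus $\pi^*A\cdot R_j=0$, and $R_j$ is the ray contracted by $\pi$. The program therefore ends with $\pi$, and its lift gives the required pair.
\end{proof}

\section{Ruled and Rational Divisors}

In this section $c=1$.

\subsection{Proof of Main Theorem \ref{main1}}

Suppose that $V$ is birational to $X'=S\times\P^1$, with $S$ smooth. Let $(\widetilde Y,W)$ be given by Lemma \ref{lemma:prepare}. If it is fibred, then $(Y,V)$ is split.

Otherwise, Theorem \ref{theorem:extend} gives a balanced pair $(Y',X')$ and a Mori fibre space $Y'\to S$. Its generic fibre $Q$ is a surface over $\CC(S)$, which is smooth because $Y'$ is terminal. The generic fibre $C\cong\P^1_{\CC(S)}$ of $X'\to S$ is an ample curve on $Q$. As $\Gamma$ is disjoint from $C$, we have $\Gamma|_Q=0$. So $K_Q\sim-2C$, and $C^2=2$ by adjunction. Thus $Q$ is a smooth quadric surface and $C$ is a plane section.

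The projection from a $\CC(S)$-point of $C$ maps $Q$ birationally to $\P^2_{\CC(S)}$ and maps $C$ birationally to a line. Projecting further from a $\CC(S)$-point outside this line, we see that $(Y',X')$ is split. Hence so is $(Y,V)$. This proves 1), and 2) follows from Remark \ref{remark:split}. \qed

\subsection{Ample Divisors}

\begin{lemma}\label{lemma:ampledivisor}
Let $V$ be a smooth ample divisor on a smooth variety $Y$ of dimension at least $4$. If $H^0(V,K_V+V|_V)\neq0$, then the assumptions of Main Theorem \ref{main1} hold.
\end{lemma}
\begin{proof}
The Lefschetz theorem gives $\Pic(Y)\cong\Pic(V)$. A non-zero section of $K_V+V|_V$ lifts to a section of $K_Y+2V$, since $H^1(Y,K_Y+V)=0$ by the Kodaira vanishing theorem.
\end{proof}

For instance, the theorem applies to smooth quadric sections of the quintic del Pezzo fivefold, and to smooth divisors of bidegree $(2,2)$ in $\P^2\times\P^3$.

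\begin{proof}[Proof of Corollary \ref{corollary:fourfold}]
Let $V\subset Y$ be the given divisor. By adjunction theory \cite[Sections 7.2 and 7.3]{BS}, one of the following holds:
\begin{itemize}
\item[i)] $Y$ is $\P^4$, a quadric, a scroll over a curve or a surface, or a quadric fibration over a curve;
\item[ii)] $K_Y\sim-3V$;
\item[iii)] $Y$ is the blow-up of a smooth fourfold $Y_1$ at a finite set of points of a smooth ample divisor $V_1$, whose strict transform is $V$, and either $Y_1=\P^4$ or $K_{Y_1}+2V_1$ is nef.
\end{itemize}
In case i), the base is dominated by $V$, so it is rational. Hence $Y$ is rational, by Tsen's theorem in the case of a quadric fibration.

In case ii), $V$ is a smooth del Pezzo threefold. Those of degree at most $3$ are not rational \cite{CG,Voisin,Grinenko}. So $Y$ is an intersection of two quadrics, a linear section of $\mathrm{Gr}(2,5)$, or $\P^2\times\P^2$, see \cite{Fujita}. All of these are rational.

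In case iii), we may assume that $K_{V_1}+V_1|_{V_1}$ is nef. By \cite[Theorem 1.5]{Horing}, if $A$ is an ample Cartier divisor on a smooth threefold and $K+A$ is nef, then $K+A$ has a non-zero section. So $Y_1$ is rational by Lemma \ref{lemma:ampledivisor} and Main Theorem \ref{main1}.
\end{proof}

Neither assumption of Main Theorem \ref{main1} can be removed.

\begin{example}
Let $V$ be a smooth hyperplane section of a smooth cubic threefold $Y$. Then $K_Y+2V\sim0$ and $V$ is rational, while $Y$ is not. Here $\Pic(Y)\to\Pic(V)$ is not surjective.
\end{example}

\begin{example}
Let $Y$ be the blow-up of a point on an abelian variety, and let $V$ be the exceptional divisor. Then $V$ is rational and $\Pic(Y)\to\Pic(V)$ is surjective. The only member of $|K_Y+2V|$ contains $V$.
\end{example}

\section{Birational Maps Between Hypersurfaces}

Let $V,V'\subset\P^{n+1}$ be smooth hypersurfaces of degrees $d\geq d'$, where $n\geq3$, and let $\phi\colon V\dashrightarrow V'$ be a birational map. Denote by $f$ the equation of $V'$.

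\subsection{Fano Hypersurfaces}

In this subsection we assume that $n/2+1\leq d\leq n+1$, and we put
\[
c=\left\lfloor\frac{d}{n+2-d}\right\rfloor\geq1,\qquad l=c(n+2-d').
\]
Then
\begin{equation}\label{eq:degree}
d'\leq d<(c+1)(n+2-d)\leq2l.
\end{equation}
The divisor $cK_{\P^{n+1}}+(c+1)V$ has degree $d-c(n+2-d)\geq0$, and $\Pic(V)$ is generated by $\O_V(1)$. So Lemma \ref{lemma:prepare} applies to $(\P^{n+1},V)$ and $\phi$. It gives a smooth balanced pair $(\widetilde Y,W)$ with a morphism $W\to V'$.

\begin{lemma}\label{lemma:ring}
Let $(Y',V')$ be a balanced pair such that $Y'$ is a Fano variety of Picard rank $1$. Then $Y'$ is isomorphic to a hypersurface
\[
\{f(x)+w\,h(x)=0\}\subset\P(1^{n+2},l),
\]
where $w$ is the coordinate of weight $l$, the divisor $V'$ is given by $w=0$, and $h$ is a non-zero form of degree $d'-l$. In particular, $d'\geq l$.
\end{lemma}
\begin{proof}
For every Weil divisor $D$ on $Y'$, the sheaf $\O_{Y'}(D)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. Either $D$ is nef or $-D$ is ample, so $H^1(Y',\O_{Y'}(D))=0$ by the Kawamata--Viehweg vanishing theorem and Serre duality. The cokernel of $\O_{Y'}(D-V')\to\O_{Y'}(D)$ is a Cohen--Macaulay sheaf on $V'$. It agrees with $\O_{V'}(D|_{V'})$ in codimension one, hence everywhere. We obtain an exact sequence
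\[
0\to H^0(Y',D-V')\to H^0(Y',D)\to H^0(V',D|_{V'})\to0.
\]

By (b), there is a Weil divisor $A$ on $Y'$ restricting to $\O_{V'}(1)$. By \eqref{eq:basic}, the divisor $V'-lA$ has trivial restriction to $V'$. So it is numerically trivial, and by the exact sequence it has a non-zero section. Thus $V'\sim lA$.

Let $\mathcal R=\bigoplus_{m\geq0}H^0(Y',mA)$, and let $w\in\mathcal R_l$ define $V'$. The exact sequence gives $\mathcal R/w\mathcal R\cong\CC[x_0,\dots,x_{n+1}]/(f)$. Hence $\mathcal R$ is generated by $w$ and by lifts of the $x_i$. It is a domain of dimension $n+2$, so there is a single relation $F$, and we may assume that $F(x,0)=f$. By \eqref{eq:degree}, this relation has the form $F=f+wh(x)$.

If $h=0$, then $Y'$ is the projective cone over $(V',\O_{V'}(l))$. The blow-up of its vertex has discrepancy
\[
\frac{n+2-d'}{l}-1=\frac1c-1\leq0.
\]
This is impossible, since $Y'$ is terminal.
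\end{proof}

\begin{proposition}\label{prop:hypersurface}
Either $(\widetilde Y,W)$ is fibred, or $\phi$ extends to a Cremona transformation. If $d'\leq2$, then $(\widetilde Y,W)$ is fibred.
\end{proposition}
\begin{proof}
Suppose that the pair is not fibred. We apply Theorem \ref{theorem:extend} to the Mori fibre space $V'\to\mathrm{pt}$. Then $\phi$ extends to a birational map $\P^{n+1}\dashrightarrow Y'$, with $Y'$ as in Lemma \ref{lemma:ring}. The projection $(x:w)\mapsto x$ is a birational map $Y'\dashrightarrow\P^{n+1}$, and it is an isomorphism where $h\neq0$. Since $\deg h<\deg f$, this open set contains the generic point of $V'$. The composition of the two maps is a Cremona transformation extending $\phi$.

If $d'\leq2$, then $l\geq n>d'$, which contradicts Lemma \ref{lemma:ring}.
\end{proof}

\subsection{Proof of Main Theorem \ref{main2}}

Replacing the map by its inverse if necessary, we may use the notation of this section.

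If $d\geq n+2$, then neither hypersurface is uniruled, so both have nef canonical class. Hence $\phi$ is an isomorphism in codimension one. It preserves the effective generator $\O(1)$ of the Picard group, so it is induced by a linear map. If $d\leq2$, then $\phi$ extends by Remark \ref{remark:split}.

In all other cases $n/2+1\leq d\leq n+1$. By Proposition \ref{prop:hypersurface} and Remark \ref{remark:fibred}, we may assume that $(\P^{n+1},V)$ is split and $c=1$. For $n=3$ or $n=4$, the equality $c=1$ forces $d=3$. So under either assumption of the theorem we have $d'\leq2$ or $d'=d$. In the first case $(\P^{n+1},V')$ is split. In the second case we apply Proposition \ref{prop:hypersurface} to $\phi^{-1}$: either $\phi^{-1}$ extends, or $(\P^{n+1},V')$ is split. When both pairs are split, $\phi$ extends by Remark \ref{remark:split}. \qed

\subsection{Congruences for Cubic Fourfolds}

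\begin{proof}[Proof of Corollary \ref{corollary:cubic}]
Assertions 1) and 2) are special cases of Main Theorem \ref{main2}. Assertion 3) follows from Main Theorem \ref{main1}, since $K_{\P^5}+2V\sim0$.

A map as in 4) restricts to a birational map $V\dashrightarrow\P^4$. Indeed, its indeterminacy locus may contain a divisor of $V$, but we mean by the condition in 4) that the intersection point with $V\setminus\Sigma$ is a point of the fibre at which the map is defined. So the restriction is dominant of degree one.

Conversely, let $V$ be rational, and take for $V'$ a hyperplane. Here $c=1$ and $\Gamma=0$. By Lemma \ref{lemma:prepare}, the morphism $\widetilde Y\to\P^5$ is an isomorphism outside a closed subset $\Sigma\subset V$ of dimension at most $2$. By Proposition \ref{prop:hypersurface}, the pair $(\widetilde Y,W)$ is fibred. So a modification $Y^*$ contains an open $\P^1$-bundle with section $W$, and the base of this bundle is rational. The morphism $Y^*\to\P^5$ is an isomorphism over a neighbourhood of $V\setminus\Sigma$. Therefore the image of a general fibre meets $V\setminus\Sigma$ transversally in exactly one point, and the induced map $\P^5\dashrightarrow\P^4$ is defined there.
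\end{proof}

The simplest instance is classical.

\begin{example}
Let $x=(x_0,x_1,x_2)$ and $y=(y_0,y_1,y_2)$ be coordinates on $\P^5$, and let $V$ be a smooth cubic containing the planes $\{x=0\}$ and $\{y=0\}$. Then $V$ is given by $P+Q=0$, where $P$ and $Q$ have bidegrees $(2,1)$ and $(1,2)$. The birational map
\[
\P^5\dashrightarrow\P^2\times\P^2\times\P^1,\qquad (x:y)\mapsto\bigl([x],[y],(P:Q)\bigr),
\]
sends $V$ birationally to $\P^2\times\P^2\times\{(1:-1)\}$. Here $\Sigma$ is the union of the two planes, and the congruence consists of the lines meeting both of them.
\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[BdFL07]{BdFL} M.~C.~Beltrametti, T.~de Fernex, A.~Lanteri, \emph{Ample subvarieties and rationally connected fibrations}, arXiv:0704.0661.

\bibitem[BI09]{BI} M.~C.~Beltrametti, P.~Ionescu, \emph{A view on extending morphisms from ample divisors}, arXiv:0907.2338.

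\bibitem[BS95]{BS} M.~C.~Beltrametti, A.~J.~Sommese, \emph{The adjunction theory of complex projective varieties}, de Gruyter, 1995.

\bibitem[Bir17]{Birkar} C.~Birkar, \emph{The augmented base locus of real divisors over arbitrary fields}, Math. Ann. 368 (2017).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CF93]{CF} F.~Campana, H.~Flenner, \emph{Projective threefolds containing a smooth rational surface with ample normal bundle}, J. Reine Angew. Math. 440 (1993).

\bibitem[CG72]{CG} H.~Clemens, P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

\bibitem[CK16]{CK} A.~Corti, A.-S.~Kaloghiros, \emph{The Sarkisov program for Mori fibred Calabi--Yau pairs}, Algebr. Geom. 3 (2016).

\bibitem[dFL20]{dFL} T.~de Fernex, C.~C.~Lau, \emph{Extending rationally connected fibrations from ample subvarieties}, arXiv:2011.10567.

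\bibitem[FL23]{FL} Y.-W.~Fan, K.-W.~Lai, \emph{New rational cubic fourfolds arising from Cremona transformations}, Algebr. Geom. 10 (2023).

\bibitem[Fan15]{Fano15} G.~Fano, \emph{Sulle variet\`a algebriche a tre dimensioni a superficie-sezioni razionali}, Ann. Mat. Pura Appl. 24 (1915).

\bibitem[Fan38]{Fano38} G.~Fano, \emph{Sulle variet\`a algebriche a tre dimensioni le cui sezioni iperpiane sono superficie di genere zero e bigenere uno}, Mem. Soc. Ital. Sci. 24 (1938).

\bibitem[Fuj90]{Fujita} T.~Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.

\bibitem[Gri04]{Grinenko} M.~Grinenko, \emph{Mori structures on a Fano threefold of index $2$ and degree $1$}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[H\"or12]{Horing} A.~H\"oring, \emph{On a conjecture of Beltrametti and Sommese}, J. Algebraic Geom. 21 (2012).

\bibitem[KKPY25]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

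\bibitem[KM98]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[MP09]{MP1} M.~Mella, E.~Polastri, \emph{Equivalent birational embeddings}, Bull. Lond. Math. Soc. 41 (2009).

\bibitem[MP12]{MP2} M.~Mella, E.~Polastri, \emph{Equivalent birational embeddings II: divisors}, Math. Z. 270 (2012).

\bibitem[Ogu17]{Oguiso} K.~Oguiso, \emph{Isomorphic quartic K3 surfaces in the view of Cremona and projective transformations}, Taiwanese J. Math. 21 (2017).

\bibitem[Ope26]{OpenAI} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[RS19]{RS1} F.~Russo, G.~Staglian\`o, \emph{Congruences of $5$-secant conics and the rationality of some admissible cubic fourfolds}, Duke Math. J. 168 (2019).

\bibitem[RS23]{RS2} F.~Russo, G.~Staglian\`o, \emph{Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds}, J. Eur. Math. Soc. 25 (2023).

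\bibitem[Sar22]{Sarikyan} A.~Sarikyan, \emph{On the rationality of Fano-Enriques threefolds}, arXiv:2208.09296.

\bibitem[Som76]{Sommese} A.~J.~Sommese, \emph{On manifolds that cannot be ample divisors}, Math. Ann. 221 (1976).

\bibitem[Voi88]{Voisin} C.~Voisin, \emph{Sur la jacobienne interm\'ediaire du double solide d'indice deux}, Duke Math. J. 57 (1988).

\bibitem[Wi\'s91]{Wisniewski} J.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991).

\end{thebibliography}

\end{document}
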